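\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmrk}{Remark}
\newenvironment{remark}{\begin{rmrk}\em}{\end{rmrk}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\overline{\mu}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\qed}{\hfill{\small Q.E.D.}\par\medskip}
\newcommand{\proof}{\noindent\textsc{Proof.} }

\begin{document}

\title{\textbf{Stepanoff flows are mixing}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider irrational linear flows on the two-torus, slowed down so that the speed has a single zero, of order $p+1\ge2$. Like Pomeau-Manneville maps of index $p$, they have an indifferent fixed point and an infinite invariant measure, but their entropy is zero. We prove that they are global-local mixing for every $p$ and every irrational slope. They are Krickeberg mixing for every irrational slope if and only if $p\le2$, and for no slope if $p\ge4$. For $p<2$, Krickeberg mixing extends to typical slowed area-preserving flows in any positive genus.
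\end{abstract}

\section{Introduction}

A `Stepanoff flow' is a linear flow of irrational slope on the two-torus whose velocity has been multiplied by a function vanishing at exactly one point. Such flows are among the oldest examples of infinite ergodic theory \cite{st,ox}. If the speed vanishes to order $p+1\ge2$, the fixed point is indifferent and the smooth invariant measure $\mu$ is infinite. Orbits alternate long laminar phases with quick trips through the rest of the space, as they do for the Pomeau-Manneville (PM) map $x\mapsto x+x^{p+1}$ mod 1. But a PM map reinjects its orbits by expansion, and a Stepanoff flow by a rotation.

Two notions of mixing are in common use in infinite measure. \emph{Krickeberg mixing} \cite{kr} asks for a rate $\rho(t)>0$ such that
\begin{equation}\label{km}
 \lim_{t\to\infty}\frac{\mu((f\circ\Phi_t)g)}{\rho(t)}=\mu(f)\mu(g)
\end{equation}
for all continuous $f,g$ supported away from the fixed points. \emph{Global-local mixing} \cite{le} asks that
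\begin{equation}\label{glm}
 \lim_{t\to\infty}\mu((F\circ\Phi_t)g)=\avg(F)\mu(g)
\end{equation}
for all $g\in L^1(\mu)$ and for a suitable class of bounded functions $F$ having an infinite-volume average $\avg(F)$.

For intermittent maps, Krickeberg mixing is due to Thaler \cite{th}, Melbourne and Terhesiu \cite{mt} and Gou\"ezel \cite{go}. Global-local mixing was proved for PM maps by Bonanno and Lenci \cite{bl}, after \cite{bgl}. It was extended in \cite{cl} and, in great generality, by Coates and Melbourne \cite{cm}. All these proofs depend on expansion, through exactness or through the spectral gap of an induced map. Hyperbolicity also underlies the results for mechanical systems \cite{dn} and skew products \cite{ghr}. One would like to know whether an intermittent system needs chaos in order to mix.

We prove that it does not. For \emph{every} irrational slope, a Stepanoff flow is
\begin{itemize}
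\item global-local mixing, for all $p\ge1$;
\item Krickeberg mixing, if $p\le2$;
\item not Krickeberg mixing, if $p\ge4$.
\end{itemize}
The threshold $p=2$ is sharp, since for each $p>2$ Krickeberg mixing fails for a residual set of slopes. It is also the threshold in the strong renewal theorem of Garsia and Lamperti \cite{gl}, whose tail exponent is $1/p$. Beyond it the analogy breaks down, for the standard PM maps are Krickeberg mixing for all $p\ge1$ \cite{go}. The third item, together with the first, gives analytic flows that satisfy (\ref{glm}) and not (\ref{km}).

The closest earlier result is Kochergin's theorem \cite{ko} that special flows over rotations under \emph{integrable} power singularities are mixing. We use his mechanism, the stretching of convex Birkhoff sums. In finite measure, however, one may throw away small sets, such as the neighborhoods of the critical points of these sums. In (\ref{km}) the correlation itself tends to zero, and these neighborhoods decide whether mixing holds. Most of our work consists in comparing them with $\rho(t)$. The growth of non-integrable sums over rotations has been studied in \cite{su,ag,ks,as}, but to our knowledge neither (\ref{km}) nor (\ref{glm}) was known for any of the flows considered here. Krickeberg mixing in zero entropy is known for horocycle flows on Abelian covers \cite{fr}, which have no fixed points.

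Section \ref{sec-setup} contains the statements and some examples. Section \ref{sec-special} gives a mixing criterion for special flows. The main theorem is proved in Section \ref{sec-pf} and its extension to other surfaces in Section \ref{sec-genus}. Two lemmas are left to the Appendix.

\section{Setup and results}\label{sec-setup}

Let $M=\R^2/\Z^2$ and let $\Phi_t$ be the flow of the vector field $r^{p+1}\cdot(\alpha,1)$, where:
\begin{itemize}
\item[(A1)] $\alpha$ is irrational; the denominators of its convergents are called $q_k$.
\item[(A2)] $r\ge0$, and $r^2$ is a $C^\infty$ function that vanishes only at $0$, where its Hessian $D^2r^2(0)$ is positive definite.
\item[(A3)] $p\ge1$.
\end{itemize}
The flow preserves the infinite measure $d\mu=r^{-p-1}dz$. We write $\mu(g)=\int g\,d\mu$ and denote by $M_0$ the complement of the set of fixed points. Krickeberg mixing means (\ref{km}) for all $f,g\in C_c(M_0)$.

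\begin{definition}\label{def-go}
A bounded Borel function $F$ on $M$ is a \textbf{global observable} if, near $0$, $F(z)=G(r(z),z/|z|)$, where $G$ is bounded and Borel on $(0,1]\times S^1$, the functions $G(u,\cdot)$ are equicontinuous, and there is a number $\avg(F)$ such that
\[
 \lim_{a\to0^+}\frac1a\int_0^aG(u,e)\,du=\avg(F)\qquad\text{for all }e\in S^1.
\]
\end{definition}

\begin{remark}
The last condition says that $G(\lambda\,\cdot,e)\to\avg(F)$ weak-$*$ as $\lambda\to0^+$. In the coordinates $(r,e)$ the density of $\mu$ is asymptotic to $r^{-p}$ times a function of $e$. Hence $\avg(F)$ is the limit of the $\mu$-averages of $F$ over $\{r\ge a\}$. No regularity in $r$ is required. For functions of $r$ alone we get exactly the class used for PM maps in \cite{bl}. It comprises all bounded functions of the speed that have an infinite-volume average if $p>1$, and a proper subclass of them if $p=1$.
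\end{remark}

\begin{remark}
For an invertible system some restriction on $F$ is unavoidable. If $E\subset M_0$ is compact and $t_j$ grows fast enough, the indicator of $\bigcup_j\Phi_{t_j}E$ has average zero, yet it equals $1$ on each $\Phi_{t_j}E$.
\end{remark}

\begin{theorem}\label{main}
Assume {\rm(A1)-(A3)}, and let $\rho(t)$ be given by {\rm(\ref{rho})} below. Then $\rho(t)\to0$, $\int^\infty\rho=\infty$, and:
\begin{itemize}
\item[(a)] The flow is global-local mixing: {\rm(\ref{glm})} holds for all global observables $F$ and all $g\in L^1(\mu)$.
\item[(b)] If $p\le2$, the flow is Krickeberg mixing with rate $\rho$.
\item[(c)] If $p=1$ and $q_{k+1}=q_k^{1+o(1)}$, as is the case for almost every $\alpha$, then
\[
 \rho(t)\sim\frac{\sqrt{\det D^2r^2(0)}}{4\pi\log t}.
\]
\item[(d)] If $\limsup_k q_{k+1}^{p/2-1}/q_k>0$, the flow is not Krickeberg mixing, with any rate. This applies to a residual set of $\alpha$ if $p>2$, and to every $\alpha$ if $p\ge4$.
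\item[(e)] For all $p$ and all $f,g\in C_c(M_0)$, as $T\to\infty$,
\[
 \int_0^T\bigl|\mu((f\circ\Phi_t)g)-\rho(t)\mu(f)\mu(g)\bigr|\,dt=o\Bigl(\int_0^T\rho(t)\,dt\Bigr).
\]
\end{itemize}
\end{theorem}

Assertion \emph{(e)} is a version, for continuous observables, of Aaronson's rational weak mixing \cite{aa}.

Now let $M$ be a compact Riemann surface with a smooth area form vol and a holomorphic 1-form $\omega\not\equiv0$ whose zeros, if any, are simple. Define the area-preserving field $Y_\beta$ by $\mathrm{vol}(Y_\beta,\cdot)=\mathrm{Re}(e^{i\beta}\omega)$. Let $r\ge0$, with $r^2\in C^\infty$ having a finite, nonempty set of zeros, all non-degenerate and distinct from those of $\omega$.

\begin{theorem}\label{genus}
If $1\le p<2$, then for almost every $\beta$ the flow of $r^{p+1}Y_\beta$ is Krickeberg mixing relative to the infinite invariant measure $r^{-p-1}\mathrm{vol}$.
\end{theorem}

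\subsection{Examples}

Take $r^2=\sin^2\pi z_1+\sin^2\pi z_2$. The flow is analytic when $p$ is odd.

\paragraph{1. A non-degenerate zero.} For $p=1$ the flow mixes in both senses for every irrational $\alpha$. For almost every $\alpha$,
\[
 \lim_{t\to\infty}\log t\;\mu((f\circ\Phi_t)g)=\frac\pi2\,\mu(f)\mu(g).
\]

\paragraph{2. Degenerate zeros.} For $p=5$ the flow is always global-local mixing and never Krickeberg mixing. For $p=3$ Krickeberg mixing fails whenever $q_{k+1}\ge q_k^2$ infinitely often. We do not know whether it holds for typical $\alpha$ when $2<p<4$.

\section{Special flows over circle exchanges}\label{sec-special}

Let $m$ be the Lebesgue measure on $\T=\R/\Z$, $\|\cdot\|$ the distance from $0$, and $\Sigma\subset\T$ a finite set. Let $R:\T\setminus\Sigma\to\T$ be injective and a translation on each component. Let $\varphi\in C^2(\T\setminus\Sigma)$, with $\inf\varphi>0$. We assume:
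\begin{itemize}
\item[(B1)] $m$ is the only probability measure $\nu$ such that $\nu(RE)=\nu(E)$ for all Borel sets $E\subset\T\setminus\Sigma$.
\item[(B2)] Near each $z\in\Sigma$, $\varphi''(x)\asymp\|x-z\|^{-2-p_z}$, where $p_z\in\{0,p\}$. At least one $p_z$ equals $p$.
\end{itemize}
Here $\asymp$ means equality up to bounded positive factors. Positive constants $c,C$ may change from line to line and may depend on the parameter $L$ introduced below. All estimates involving $t$ are meant for large $t$.

By (B1) no orbit is finite, and orbit segments equidistribute uniformly as their length grows. Put $S_n=\sum_{l<n}\varphi\circ R^l$ and $\Sigma_n=\bigcup_{0\le l<n}R^{-l}\Sigma$, and let $\delta_n(x)$ be the distance from $x$ to $\Sigma_n$. A \emph{gap of level $n$} is a component $I$ of $\T\setminus\Sigma_n$, and the pair $w=(n,I)$ is a \emph{word of length $n$}. The lengths $|I|$ tend to $0$ uniformly as $n\to\infty$. On $I$ the map $R^n$ is a translation, $\delta_n(x)=\min_{l<n}\mathrm{dist}(R^lx,\Sigma)$, and $S_n\to\infty$ at both ends. Let $v(w)$ be the minimum of $S_n$ on $I$, attained at $x_w$. Define
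\begin{equation}\label{rho}
 A(t)=\sum_{n\ge1}m\{S_n\le t\},\qquad \rho(t)=A(t+1)-A(t)=\sum_w\rho_w(t),
\end{equation}
where $\rho_w(t)=m\{x\in I:t<S_n(x)\le t+1\}$ is the \emph{weight} of $w$.

\begin{lemma}\label{convex}
Let $\psi(x)=\sum_{z\in\Sigma}\|x-z\|^{-2-p_z}$. There is $n_0$ such that, for $n\ge n_0$, $S_n''\asymp\sum_{l<n}\psi\circ R^l$. Moreover $S_n''\delta_n^2\ge c$, $S_n''(y)\asymp S_n''(x)$ for $|y-x|\le\delta_n(x)/2$, and on each word
\begin{equation}\label{slope}
 (S_n')^2\ge c\,S_n''\min\{S_n-v(w),\,S_n''\delta_n^2\}.
\end{equation}
\end{lemma}

\proof We have $c\psi-C\le\varphi''\le C\psi$. Since $\psi$ is not integrable, its Birkhoff averages diverge uniformly. This gives the first claim, and the next two follow. If $|x-x_w|\le\delta_n(x)/2$, then $|S_n'(x)|\ge cS_n''(x)|x-x_w|$, while $S_n(x)-v(w)\le|S_n'(x)|\,|x-x_w|$. Otherwise $|S_n'(x)|\ge cS_n''(x)\delta_n(x)$. \qed

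Thus, for $n\ge n_0$, the image of $m|_I$ under $S_n$ has a density $\omega_w$ that vanishes below $v(w)$ and is \emph{decreasing} above it. (The same monotonicity holds for $n<n_0$ at large values.) These densities play the role of the monotone densities of \cite{bgl,bl}. What can spoil mixing is their singularity at $v(w)$.

Given $L\ge1$, we call $w$ \emph{critical} at time $t$ if $|v(w)-t|\le L$. Along nested gaps $v$ grows by at least $\inf\varphi$ per level, so
\begin{equation}\label{overlap}
 \text{each point lies in the gaps of at most $C$ critical words.}
\end{equation}
Set
\[
 \cB_L(t)=\sum_{w:\,n\ge n_0}m\bigl\{x\in I:\ |S_n-t|\le L,\text{ and $w$ is critical or }S_n''\delta_n^2\le L\bigr\}.
\]
This is increasing in $L$. Finally, for $\Psi\in C_c(\T^2\times\R)$, let
\[
 U_t(\Psi)=\sum_{n\ge0}\int\Psi(x,R^nx,S_n(x)-t)\,dx.
\]

\begin{proposition}\label{criterion}
For all $\Psi$ and $\eps>0$ there is $L$ such that, for $t\ge L$,
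\[
 \Bigl|U_t(\Psi)-\rho(t)\int\Psi\Bigr|\le\eps\rho(t)+L\,\cB_L(t).
\]
\end{proposition}

\proof Let $\Psi$ be supported where its last argument $s$ satisfies $|s|\le\ell$, with $\ell\ge1$. Fix $K$ large and $B\ge n_0$, and write $\cB=\cB_{K+\ell}(t)$. Call $w$ regular if $n>B$ and $v(w)\le t-\ell-K$.

Each fixed level contributes $O(t^{-1-1/p})$ to the mass of $U_t$ on $\{|s|\le\ell\}$. It also contributes at least $ct^{-1-1/p}$ to $\rho(t)$ for large $t$, with $c$ independent of the level, because $S_n'-\varphi'$ is bounded near $\Sigma$. So the words with $n\le B$ contribute $o(\rho(t))$. The other irregular words contribute at most $\cB$.

For regular $w$, by (\ref{slope}),
\begin{align*}
 \Delta_w&:=\omega_w(t-\ell)-\omega_w(t+\ell)=\int_{I\cap\{|S_n-t|\le\ell\}}\frac{S_n''}{(S_n')^2}\,dx\\
 &\le\frac{C\ell}K(\rho_w+\Delta_w)+Cm\{x\in I:|S_n-t|\le\ell,\ S_n''\delta_n^2\le K\}.
\end{align*}
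Hence $\sum\Delta_w\le C(\ell\rho/K+\cB)$. On $[t-\ell,t+\ell]$ we have $|\omega_w-\rho_w|\le\Delta_w$, and the gaps are short when $B$ is large. Therefore
\begin{equation}\label{flat}
 U_t(\Psi)=\sum_{w\text{ regular}}\rho_w\int\Psi(x_w,R^nx_w,s)\,ds+O(\rho/K+\cB)+(\eps_B+o(1))\rho,
\end{equation}
where $\eps_B\to0$ as $B\to\infty$ and the implied constant depends on $\Psi$. Also, the regular weights add up to $\rho+O(\cB)+o(\rho)$.

Suppose that the proposition fails for $L=j$ at time $t_j\ge j$, for every $j$. By (\ref{flat}), $|U_t(\Psi)|=O(\rho+\cB)$, so $\cB_j(t_j)=o(\rho(t_j))$. Apply (\ref{flat}) to arbitrary test functions and let $K,B\to\infty$. It follows that $U_{t_j}/\rho(t_j)$ converges vaguely, along a subsequence, to $\nu\otimes ds$, where $\nu$ is a probability measure on $\T^2$.

Apart from the term $n=0$, $U_t$ is invariant under the two maps
\[
 (x,y,s)\mapsto(x,Ry,s+\varphi(y)),\qquad(x,y,s)\mapsto(Rx,y,s-\varphi(x)).
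\]
Both are homeomorphisms between open sets, so the invariance passes to the limit. By (B1), the first gives $\nu=\nu_1\otimes m$ and the second $\nu_1=m$. This contradicts the choice of $t_j$. \qed

\section{Proof of the main theorem}\label{sec-pf}

\subsection{Reduction to a special flow}\label{sec-red}

Use the coordinates $(x,y)\mapsto(x+\alpha y,y)$, with $x\in\T$ and $|y|\le1/2$. The flow is vertical, and its return map to $\{y=-1/2\}$ is $Rx=x+\alpha$, with $\Sigma=\{0\}$. The time needed to reach $(x,y)$ from the section is $\tau(x,y)=\int_{-1/2}^yr^{-p-1}$. The roof is $\varphi(x)=\tau(x,1/2)$, and $d\mu=dx\,d\tau$.

Let $r_0^2$ be the quadratic part of $r^2$. As $\lambda\to0^+$, $\lambda^{-1}r(\lambda\,\cdot)\to r_0$ in $C^2_{loc}(\R^2\setminus0)$. Also $|\partial_x^jr^{-p-1}|\le C|(x,y)|^{-p-1-j}$. By dominated convergence,
\begin{gather}
 \lambda^p\tau(\lambda x,\lambda y)\to\tau_0(x,y):=\int_{-\infty}^yr_0(x,u)^{-p-1}du\quad\text{in }C^1_{loc}(\{x\ne0\}),\label{tau}\\
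 \varphi^{(j)}(x)\sim(c_0|x|^{-p})^{(j)}\quad(x\to0,\ j=0,1,2),\label{roof}
\end{gather}
where $c_0=\tau_0(1,\infty)$. So (B1)-(B2) hold. For $p=1$, $c_0=2\pi/\sqrt{\det D^2r^2(0)}$.

If $f,g$ are continuous and compactly supported in the collar $\{0<\tau<\inf\varphi\}$ then, in the coordinates $(x,\tau)$ and for large $t$,
\begin{equation}\label{corr}
 \mu((f\circ\Phi_t)g)=U_t(\Psi),\qquad\Psi(x,y,s)=\int g(x,u)f(y,u-s)\,du .
\end{equation}
Every orbit in $M_0$ meets the section, so every element of $C_c(M_0)$ is a finite sum of time translates of such functions. Thus all correlations have the form $U_t(\Psi)$, with $\int\Psi=\mu(f)\mu(g)$. By Proposition \ref{criterion},
\begin{equation}\label{suffices}
 \cB_L(t)=o(\rho(t))\text{ for all }L\quad\Longrightarrow\quad\text{Krickeberg mixing with rate }\rho.
\end{equation}

\subsection{The gaps of a rotation}

We say that $w$ has \emph{rank} $k$ if $q<n\le Q$, where $q=q_k$ and $Q=q_{k+1}$. Put $\theta=\|q\alpha\|\in(1/(2Q),1/Q)$. We recall some standard facts on continued fractions.
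\begin{itemize}
\item Any $Q$ consecutive points of an orbit are $\theta$-separated. Any $q$ consecutive points are $1/(2q)$-separated and leave gaps shorter than $2/q$.
\item $\|l\alpha\|\ge|l|\theta/q$ for $|l|\le Q/2$.
\item For $q<n\le Q$, $\Sigma_n$ consists of $q$ arithmetic progressions of step $\theta$, each with $\lfloor n/q\rfloor$ or $\lceil n/q\rceil$ points. The gaps inside them have length $\theta$ and are called \emph{short}. The $q$ remaining gaps are called \emph{long} and have length $\asymp\theta(1+(Q-n)/q)$. As $n$ varies, the long gaps form $q$ nested chains.
\end{itemize}
Let $h_n(\delta)=\min\{n/q,1+\delta/\theta\}$ and $\delta=\delta_n(x)$. For $\sigma>1$,
\[
 \sum_{l<n}\|x+l\alpha\|^{-\sigma}\asymp h_n(\delta)\,\delta^{-\sigma}.
\]
The lower bound, which also holds for $\sigma=1$, comes from the progression nearest to $x$. The upper bound comes from $\theta$-separation, or from splitting the sum into blocks of length $q$. With $H_n(\delta)=h_n(\delta)\delta^{-p}$ we get
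\begin{equation}\label{H}
 S_n''\asymp\frac{H_n(\delta)}{\delta^2},\qquad|S_n'|\le C\frac{H_n(\delta)}\delta,\qquad S_n\ge cH_n(\delta),
\end{equation}
and $S_n\asymp H_n(\delta)$ if $p>1$. For $\eps\le1$, $\eps^{1-p}\le H_n(\eps\delta)/H_n(\delta)\le\eps^{-p}$.

Set $H_w=H_n(|I|)$ and $\gamma(w)=|I|H_w^{-1/2}$. Then $S_n''\ge c\gamma(w)^{-2}$ on $I$, and
\begin{equation}\label{Hw}
 H_w\asymp Q^p\ \text{ for short words},\qquad H_w\asymp n|I|^{1-p}\ \text{ for long words}.
\end{equation}
We call $w$ \emph{alive} at time $t$ if $v(w)\le t$. Since $|S_n'|\le CS_n^{1+1/p}$,
\begin{equation}\label{minweight}
 \rho_w(t)\ge ct^{-1-1/p}\qquad\text{for every alive word}.
\end{equation}
The following finer estimate is proved in Appendix \ref{app-w}.

\begin{lemma}\label{weights}
Let $w=(n,I)$, with $n$ large.
\begin{itemize}
\item[(a)] $\delta_n(x_w)\asymp|I|$. Hence $S_n''\asymp\gamma(w)^{-2}$ within distance $c|I|$ of $x_w$.
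\item[(b)] Let $x\in I$, $\delta=\delta_n(x)$ and $H=H_n(\delta)$. If $w$ is alive and $S_n(x)\ge t-KH$, then $\rho_w(t)\ge c_K\delta/H$.
\end{itemize}
\end{lemma}

On $\{|S_n-t|\le L\}$ we have $S_n''\delta_n^2\ge c\delta_n^{-p}\to\infty$. Therefore
\begin{equation}\label{C}
 \cB_L(t)\le C\,\cC_L(t),\qquad\text{where}\quad\cC_L(t):=\sum_{w\text{ critical}}\gamma(w).
\end{equation}
By (\ref{overlap}) and $\gamma(w)\le|I|^{1+p/2}$, $\cC_L(t)\to0$. Now, $U_t$ gives mass at most $1$ to the open set $\{-\varphi(y)<s<0\}$, whose Lebesgue measure is infinite. So Proposition \ref{criterion} forces $\rho(t)\to0$. Clearly $A(t)\to\infty$, whence $\int^\infty\rho=\infty$.

\subsection{Global-local mixing}

We prove \emph{(a)}. We may assume $|F|\le1$ and $\avg(F)=0$. Indicators of rectangles in the coordinates $(x,\tau)$ span a dense subspace of $L^1(\mu)$. So it suffices to show that $\int_EF(\Phi_tx)\,dx\to0$ for every arc $E$ of the section. Put
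\[
 J_w=\{x\in I:S_n(x)\le t\},\qquad P_w=\{x\in J_w:S_{n+1}(x)>t\}.
\]
The sets $P_w$ partition $\T$, up to a set of measure $o(1)$. Fix $\eta>0$.

The words with $|J_w|\le\eta|I|$ account for measure at most $\eta$. Indeed, the shortest ones among them have disjoint gaps, and the $J_w$ are nested along nested gaps. The words of bounded length account for measure $o(1)$. So do those for which $\|R^nx\|$ stays bounded below on $I$, because then $t-C<S_n\le t$ on $P_w$, and $\rho\to0$. Finally, by convexity $P_w\setminus\{-n\alpha\}$ has at most four components, and the gaps containing an endpoint of $E$ shrink to it. Thus \emph{(a)} follows from the next lemma.

\begin{lemma}
Let $t\to\infty$ along a sequence, with words $w$ such that $n\to\infty$, $\sup_I\|R^nx\|\to0$ and $|J_w|>\eta|I|$. Let $P$ be a component of $P_w\setminus\{-n\alpha\}$ with $|P|\ge c\,m(P_w)>0$. Then the mean of $F\circ\Phi_t$ over $P$ tends to $0$.
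\end{lemma}

\proof We pass to subsequences freely. Let $x_*$ be the midpoint of $P$ and $\lambda=\|R^nx_*\|$. Write $x=x_*+\sigma|P|/2$, with $|\sigma|<1$, and set
\[
 \xi(\sigma)=R^nx/\lambda=\pm1+b\sigma,\qquad s(\sigma)=\lambda^p(t-S_n(x)),
\]
where $b=|P|/(2\lambda)\le1$. The function $s$ is concave and non-negative, and $s(0)\le\lambda^p\varphi(R^nx_*)\le C$. So it is bounded. By Lemma \ref{convex}, $s''$ has bounded distortion on compact subsets of $(-1,1)$, hence it is locally bounded. We may assume that $b\to b_\infty$, $\xi\to\xi_\infty$ and $s\to s_\infty$ in $C^1_{loc}$.

\emph{Step 1: $s_\infty>0$.} By concavity it suffices to exclude that $s(0)\to0$. Suppose this happens and fix $K$. At points of $J_w$ with $|\sigma|\le K$ we have $s\le(1+K)s(0)\to0$, whereas $\lambda^p\varphi(R^nx)\ge c_K$. These points thus belong to $P_w$. Since $m(P_w)\le C|P|$, for $K$ large they exhaust $J_w$, and so $|P|\ge c|I|$. But then
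\[
 s(0)\ge\tfrac12\inf|s''|\ge c\lambda^p|P|^2|I|^{-p-2}\ge c,
\]
a contradiction.

\emph{Step 2: the form of $s_\infty$.} Let $\zeta_l$, $l<n$, be the $\sigma$-coordinates of the points of $\Sigma_n$. By (\ref{roof}) and the proof of Lemma \ref{convex}, uniformly on $(-1,1)$,
\begin{equation}\label{poles}
 -s''(\sigma)=(1+o(1))\,p(p+1)c_0\,b^{-p}\sum_{l<n}|\sigma-\zeta_l|^{-p-2},
\end{equation}
and this is bounded at $\sigma=0$.

If $b_\infty=0$, then $\min|\zeta_l|\to\infty$. So $s$ converges on all of $[-1,1]$ to a polynomial of degree at most 2. At each end of $P$ either $S_n=t$ or $S_{n+1}=t$. The latter cannot hold at both ends, since $S_{n+1}$ is convex. Thus $s_\infty$ vanishes at one end and, by Step 1, is not constant.

If $b_\infty>0$, the $\zeta_l$ converge to a locally finite family $(\zeta_i^\infty)$, possibly empty. By (\ref{poles}), $-s_\infty''=c_1\sum_i|\sigma-\zeta_i^\infty|^{-p-2}+c_2$, with $c_1>0$. So $s_\infty$ extends analytically to an open interval $\hat I\supset(-1,1)$ and tends to $-\infty$ at any finite endpoint of $\hat I$.

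In both cases the open set $\Omega=\{\sigma\in(-1,1):s_\infty<c_0|\xi_\infty|^{-p}\}$ has full measure; in the second case this is because $|\xi_\infty|^{-p}$ is strictly convex. On $\Omega$ the equation $\tau_0(\xi_\infty,y_\infty)=s_\infty$ defines an analytic curve $z_\infty=(\xi_\infty,y_\infty)$. By (\ref{tau}), $\lambda^{-1}\Phi_tx\to z_\infty(\sigma)$ in $C^1_{loc}(\Omega)$.

\emph{Step 3: $r_0\circ z_\infty$ is not constant on any interval.} If $b_\infty=0$, $z_\infty$ moves along a vertical line, and the claim is clear. Let $b_\infty>0$, and suppose that an arc of $z_\infty$ lies on an ellipse $\{r_0=\mathrm{const}\}$. Write the corresponding branch of the ellipse as $y=Y(\xi)$. Then
\[
 s_\infty(\sigma)=\tau_0\bigl(\xi_\infty(\sigma),Y(\xi_\infty(\sigma))\bigr)
\]
on an interval. Continue this identity analytically in the direction of increasing $|\xi_\infty|$, up to the value $\sigma_1$ at which the ellipse has a vertical tangent. The right side stays bounded, so $\sigma_1\in\hat I$. Its derivative blows up at $\sigma_1$, since $\partial_y\tau_0>0$. This is impossible.

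\emph{Step 4.} By analyticity, $(r_0\circ z_\infty)'\ne0$ almost everywhere. Up to a set of arbitrarily small measure, split $(-1,1)$ into finitely many compact intervals on each of which this derivative does not vanish and the direction of $z_\infty$ is close to a constant $e$. On such an interval we may replace $F(\Phi_tx)$ by $G(\lambda u,e)$, where $u=\lambda^{-1}r(\Phi_tx)$, with an error that is small by equicontinuity. The image of $d\sigma$ under $u$ has a density that converges in $L^1$, while $G(\lambda\,\cdot,e)\to0$ weak-$*$. So the integral of $G(\lambda u,e)$ tends to $0$. \qed

\subsection{Krickeberg mixing}

By (\ref{suffices}) and (\ref{C}), assertion \emph{(b)} is a consequence of the following result.

\begin{proposition}\label{count}
If $1\le p\le2$, then $\cC_L(t)=o(\rho(t))$ for every $L$.
\end{proposition}

\proof Let $\Theta(n)=\sum_{i\le n}(n/i)^p$. By the spacing properties above, words of rank $k$ satisfy $c\Theta(q)\le v(w)\le C\Theta(Q)$. Since $q_{k+2}\ge2q_k$, the critical words have boundedly many ranks, and these diverge with $t$. We treat one rank at a time.

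If the left endpoint of $I$ is $-i\alpha$, write $w=[i,j]$, with $j=n-1-i$. This identifies the words with the pairs of non-negative integers. In the variable $u=x+i\alpha\in(0,|I|)$,
\[
 S_n=\sum_{l=-i}^j\varphi(u+l\alpha).
\]
Decreasing $i$ or $j$ by one does not shrink the range of $u$, and it lowers $v$ by at least $\inf\varphi$. So each row and each column contains at most $C$ critical words. For any nonempty set $\cK$ of critical words, then,
\begin{equation}\label{durfee}
 \#\cK\le C(D+1),\qquad D=D(\cK):=\max_{[i,j]\in\cK}\min\{i,j\}.
\end{equation}
Let $n$ be the length of a word $w=[i,j]$ attaining this maximum. We claim that, for some $B_t\to\infty$,
\begin{equation}\label{sub}
 \text{at least $c(D+B_t)n$ words with length in $[n/2,n]$ are alive.}
\end{equation}
Indeed, all but $C$ of the words $[i',j']$ with $i/2\le i'\le i$ and $j/2\le j'\le j$ are alive, which gives $c(D+1)n$ words. Moreover, for $n/2\le n'\le3n/4$, the gaps of level $n'$ that contain the points $x_w+l\alpha$, $0\le l\le n/4$, are alive. Their number diverges with $n$, because the points become dense and the gaps shrink. We may take $B_t\le q$.

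\paragraph{The case $1<p\le2$.} Let $\cK$ be the set of all long, or of all short, critical words of rank $k$. We show that all $\gamma(w)$, $w\in\cK$, are comparable to one number $\gamma$, and that
\begin{equation}\label{key}
 \rho(t)\ge c(D+B_t)\,t^{1/p-1/2}\,\gamma .
\end{equation}
For $p<2$ this and (\ref{durfee}) finish the proof.

\emph{Long words.} Here $t\asymp n|I|^{1-p}$, and up to constants both factors increase with $n$. So $n$ and $\lambda=|I|$ are determined up to constants, and $\gamma=\lambda t^{-1/2}$. As $n\lambda\ge c$, we have $n\ge ct^{1/p}$. Let $n/2\le n'\le n$. Wherever $S_{n'}\le t+1$ we have $\delta_{n'}\ge c\lambda$. For $n'>q$ this follows from (\ref{H}) and $H_{n'}(\eps\lambda)\ge c\eps^{1-p}t$. For $n'\le q$ it follows from $t\asymp\lambda^{-p}$. Since $|S_{n'}'|\le CS_{n'}/\delta_{n'}$, each word in (\ref{sub}) has weight at least $c\lambda/t$. This gives (\ref{key}).

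\emph{Short words.} Here $t\asymp Q^p$ and $\gamma=t^{-1/p-1/2}$. By (\ref{minweight}) it suffices to find $c(D+B_t)Q$ alive words. Let $K$ be a large constant. If $Q\le Kq$, use (\ref{sub}). If $Q>Kq$, the long words with $q<n\le Q/2$ have $v\le CQq^{p-1}\le t$. There are at least $qQ/4$ of them, which is enough when $D\le Kq$.

Suppose finally that $D>Kq$. Let $u\in(0,\theta)$ be the minimum point of a word of $\cK$ with $i,j\ge D$, so that $\sum_{|l|\le D}\varphi(u+l\alpha)\le t+L$. From this sum remove the terms with $l<-\eps D$, and add those with $D<l\le Q/2$. The removed terms include the multiples of $q$ with $\eps D<|l|\le3\eps D$. If $\eps K\ge1$, these add up to at least
\[
 c\,\eps^{1-p}\,\theta^{-p}(D/q)^{1-p}.
\]
The added points are $\theta$-separated and at distance at least $D\theta/(2q)$ from $0$. They add up to at most $C\theta^{-p}(D/q)^{1-p}$. As $\theta^{-p}(D/q)^{1-p}\ge Q$, a small constant $\eps$ makes the new sum less than $t$. All gaps in question have length at least $\theta>u$. So every $[i',j']$ with $i'\le\eps D$ and $j'\le Q/2$ is alive, and (\ref{key}) is proved.

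\paragraph{The endpoint $p=2$.} Now (\ref{key}) only gives $\rho\ge c(D+B_t)\gamma$, and we need an extra small factor. Truncation and Markov's inequality give $m\{S_h>Kh^2\}\le CK^{-1/2}$. Hence $\sum_h\int_ES_h^{-1/2}dm=\infty$ whenever $m(E)>0$, that is, $\sum_hS_h^{-1/2}=\infty$ almost everywhere.

Fix $\eps>0$ and $h_0$ with $h_0\inf\varphi\ge L+1$. There exist $h_1$ and a finite union $V$ of closed arcs, disjoint from $\Sigma_{h_1}$, such that $m(V)>1-\eps$ and $\sum_{h_0\le h\le h_1}S_h^{-1/2}>1/\eps$ on $V$. Let $w=[i,j]\in\cK$, with $i\ge h_1$ and $-i\alpha\in V$, and let $h_0\le h\le h_1$. For $0<u<|I|$, the sum associated with $[i-h,j]$ equals $S_n-S_h(-i\alpha)+o(1)$. By Lemma \ref{weights}\emph{(a)}, $|S_n'|\le C\gamma^{-1}(S_n-v(w))^{1/2}$ near $x_w$. Therefore
\[
 \rho_{[i-h,j]}(t)\ge c\,\gamma\,S_h(-i\alpha)^{-1/2},
\]
and these words together have weight at least $c\gamma/\eps$. Different $j$ give different words. So the critical words just considered contribute at most $C\eps\rho$ to $\cC_L$.

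By equidistribution, at most $C(\eps D+C_\eps)$ other words of $\cK$ have $i\le j$. They contribute at most $C\eps\rho+o(\rho)$. The words with $j<i$ are treated in the same way, using backward sums. Since $\eps$ is arbitrary, this case is settled.

\paragraph{The case $p=1$.} We shall use repeatedly that
\begin{equation}\label{block}
 \text{$q$ consecutive terms at distance $\ge\delta$ from $0$ sum to at most }C(\delta^{-1}+q\log q).
\end{equation}
By (\ref{Hw}), $H_w\asymp n$ for long words and $H_w\asymp Q$ for short ones; in particular $H_w\ge cn$. Evaluate $S_n$ at the midpoint of $I$, using (\ref{block}) for long words with $n\le Q/2$ and $\theta$-separation otherwise. This gives $v(w)\le CH_w\log n$. So critical words satisfy $ct/\log t\le H_w\le Ct$. We divide them into three types.

\emph{Type I: long with $n|I|\le t^{0.1}$, or short with $n\ge t^{0.9}$.} These words have $n\ge t^{0.9}$ and $\gamma(w)\le t^{-1.3}$. By (\ref{minweight}) and (\ref{sub}), $\rho\ge c(D+1)t^{-1.1}$. By (\ref{durfee}) their contribution is $o(\rho)$.

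\emph{Type II: long with $n|I|>t^{0.1}$.} Take such a word with the largest $\gamma(w)$, and let $\lambda=|I|$. The long words form $q$ chains, so this type contributes at most $C\Gamma$, where $\Gamma=q\lambda n^{-1/2}$. Let $x_0$ be the midpoint of $I$ and $N=\lfloor qn\lambda/(8\log q)\rfloor$, so that $4q\le N\le n/4$. For $0\le l<q$ and $n-N\le n'\le n-2q$, the word of length $n'$ whose gap contains $x_0+l\alpha$ is alive. By (\ref{block}),
\[
 S_{n'}(x_0+l\alpha)\ge t-L-C(N/q)(\lambda^{-1}+q\log q)\ge t-Cn.
\]
At this point $\delta_{n'}\ge\lambda/2$ and $H_{n'}(\delta_{n'})\asymp n$. By Lemma \ref{weights}\emph{(b)} the word has weight at least $c\lambda/n$. Each level provides at least $q/4$ distinct words, whence
\begin{equation}\label{II}
 \rho\ge c\,qN\lambda/n\ge c\,n\Gamma^2/\log q.
\end{equation}
If $n\le Q/2$, then $\Gamma\asymp n^{-1/2}$ and $\rho\ge c/\log q$, so $\Gamma=o(\rho)$. If $n>Q/2$, we have $\rho\ge cQ\Gamma^2/\log q$ and $q\le2/\lambda\le CQ^{0.9}$.

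\emph{Type III: short with $n<t^{0.9}$.} This type contributes at most $C\Gamma$, where $\Gamma=(D+1)Q^{-3/2}$. Suppose $D\ge4q$, and let $[i,j]$ attain the maximum in (\ref{durfee}). The words $[i-a,j-a']$ with $D/4\le a,a'\le D/2$ are alive. At $u=\theta/2$ the removed points are at distance at least $D\theta/(4q)$ from $0$. By (\ref{block}) they add up to at most $C(Q+D\log q)\le CQ$. Lemma \ref{weights}\emph{(b)} gives each of these words weight at least $cQ^{-2}$, so
\begin{equation}\label{III}
 \rho\ge cD^2Q^{-2}\ge cQ\Gamma^2.
\end{equation}

In Type III, and in Type II with $n>Q/2$, we have $t\ge cQ$ and $q\le Q^{0.95}$. We claim that then
\begin{equation}\label{bulk}
 \rho(t)\ge\frac{cq}{Q\log^3q}.
\end{equation}
This will finish the proof. For Type III with $D<4q$ it gives $\Gamma=o(\rho)$ at once. In the other cases, its product with (\ref{II}) or (\ref{III}) gives $\rho\ge c\,\Gamma\sqrt q/\log^2q$, and $q\to\infty$.

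Let $K$ be a large constant. If $t\le KQ\log q$, all long words with $q<n\le cQ/\log q$ are alive, by (\ref{block}). Then (\ref{bulk}) follows from (\ref{minweight}).

If $t>KQ\log q$, set $n_1=\lfloor Q/10\rfloor$ and
\[
 E=\{x:\delta_Q(x)\ge\theta/4,\ \delta_{n_1}(x)\ge1/(100q)\}.
\]
The description of $\Sigma_n$ shows that $m(E)\ge1/3$. By (\ref{block}), $S_{n_1}\le t$ on $E$. Next, truncate $\varphi$ at a height $CQ$ chosen so that $\varphi$ is unchanged on $\{\|x\|\ge\theta/4\}$. The truncated function has variation $O(Q)$. By the Denjoy-Koksma inequality, its sums of length $Q$ at any two points differ by $O(Q)$. Taking one of the points to be the midpoint of a critical gap, we get $S_Q\ge t-CQ$ everywhere.

Consequently, by (\ref{block}), each $x\in E$ has $q$ levels $n\in[Q/20,Q]$ with $t-CQ\le S_n(x)\le t$. For these, $H_n(\delta_n(x))\asymp Q$. By Lemma \ref{weights}\emph{(b)}, the corresponding word satisfies $\delta_n(x)\le CQ\rho_w(t)$. So the points $x$ that lead to a given word $w$ have measure at most $CQ\rho_w(t)$. Summing over $w$ gives $q/3\le CQ\rho(t)$, which proves (\ref{bulk}). \qed

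\subsection{The remaining assertions}

\noindent\textsc{Proof of} \emph{(c)}. Fix a small $\eps>0$ and put $\Delta=t^{1-\eps}$. By (\ref{overlap}), the words with $v(w)$ in a unit interval near $t$ satisfy $\sum\gamma(w)\le C(t^{-1}\log t)^{1/2}$. By convexity, $\rho_w(t')\le C\gamma(w)(1+|t'-v(w)|)^{-1/2}$, and the weight of an alive word decreases. Hence, for $t-\Delta\le t'\le t''\le t+\Delta$,
\[
 \rho(t'')\le\rho(t')+C(t^{-\eps}\log t)^{1/2}.
\]
Thus, up to $o(1/\log t)$, $\rho(t)$ lies between its means over $[t,t+\Delta]$ and $[t-\Delta,t]$. It suffices to show, for $t'\in\{t-\Delta,t\}$, that
\begin{equation}\label{incr}
 A(t'+\Delta)-A(t')=(1+O(\eps))\frac\Delta{2c_0\log t}.
\end{equation}

Let $\Lambda=t^{1-2\eps}$ and $\varphi_\Lambda=\min\{\varphi,\Lambda\}$, so $\int\varphi_\Lambda\sim2c_0\log\Lambda$. By the Denjoy-Koksma inequality and the hypothesis on $q_k$, a sum of $n\le Ct$ consecutive values of $\varphi_\Lambda$ equals $n\int\varphi_\Lambda+O(\Lambda t^{o(1)})$. The same argument gives $S_n\ge cn\log n$.

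Let $N(x)$ be the number of returns of $x$ to the section during $(t',t'+\Delta]$. Its integral is the left side of (\ref{incr}). Let $Z(x)$ be the part of that time spent in passages longer than $\Lambda$. Then
\[
 \Delta=N(x)\int\varphi_\Lambda+O(Z(x))+o(\Delta).
\]
The measure of the points that are in such a passage at a given time $T\le2t$ is
\[
 \int_{\varphi>\Lambda}\#\{n\ge0:T-\varphi(y)<S_n(y-n\alpha)\le T\}\,dy\le\frac C{\log t}\int_{\varphi>\Lambda}\min\{\varphi,2t\}\le C\eps.
\]
So $\int Z\le C\eps\Delta$, and (\ref{incr}) follows. \qed

\noindent\textsc{Proof of} \emph{(d)}. The hypothesis forces $p>2$. Suppose that the flow is Krickeberg mixing with some rate. Apply (\ref{corr}) to functions of $\tau$ alone and to their time translates. Approximating indicators of intervals from above and below, we get
\begin{equation}\label{blackwell}
 A(t+s')-A(t+s)=(s'-s+o(1))\rho(t),
\end{equation}
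uniformly for bounded $s,s'$.

Let $E_0$ be the short gap of level $q+1$, and let $t_0\asymp Q^p$ be the minimum of $S_{q+1}$ on it. For $i<n-q$ we have $S_n\ge t_0$ on $E_0-i\alpha$. These arcs contain all but at most $q$ of the gaps of level $n$, and they contain all of them if $n\ge Q+2q$. So at most $3qQ$ words have $v(w)<t_0$, and their lengths are less than $3Q$. On such words $S_n\le C\delta_n^{-p}(1+\delta_n/\theta)$, so $S_n>t_0/2$ forces $\delta_n\le C\theta$. Therefore
\[
 A(t_0)-A(t_0/2)\le Cq,
\]
and $\rho(T)\le CqQ^{-p}$ for some $T\in[t_0/2,t_0-1]$.

Let $t_1\le t_0$ be the smallest value of $v$ larger than $T$, and put $T'=\max\{T,t_1-1\}$. The weights of alive words decrease, so $\rho(T')\le\rho(T)$. On the other hand $|S_n''|\le CS_n^{1+2/p}$. A word with $v(w)=t_1$ thus gives, for $0<\eps<1$,
\[
 A(t_1+\eps)-A(t_1)\ge c\sqrt\eps\,Q^{-1-p/2}.
\]
By (\ref{blackwell}) at time $T'$, $Q^{p/2-1}/q\le C\sqrt\eps$ for all large $k$. As $\eps$ is arbitrary, this contradicts the hypothesis. \qed

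\noindent\textsc{Proof of} \emph{(e)}. By Proposition \ref{criterion} and (\ref{C}), it suffices to show that
\[
 \sum_{v(w)\le T+L}\gamma(w)=o(A(T)).
\]
Fix $K$. The words with $v(w)>T-K$ contribute $o(1)$. By Lemma \ref{weights}\emph{(a)}, all but finitely many words satisfy $m\{x\in I:S_n\le v(w)+K\}\ge c\sqrt K\gamma(w)$. So the words with $v(w)\le T-K$ contribute at most $CK^{-1/2}A(T)+C_K$. \qed

\section{Flows on other surfaces}\label{sec-genus}

Choose a closed transversal to $Y_\beta$ that avoids the fixed points. Parametrize it by the transverse measure, normalized to have total mass $1$; this only rescales $\mu$. Let $R$ and $\varphi$ be the return map and the return time. Let $\Sigma$ be the set of points that go into a fixed point before returning. Fix a point $z_0\in\Sigma$ that goes into a zero of $r$, and note that $R$ extends to a translation near $z_0$. Let $\eps_n$ be the smallest length of a gap of level $n$. The next lemma is proved in Appendix \ref{app-g}.

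\begin{lemma}\label{typical}
For almost every $\beta$, {\rm(B1)-(B2)} hold and:
\begin{itemize}
\item[(a)] $\eps_n\ge n^{-1-o(1)}$.
\item[(b)] The points of any orbit segment of length $n$ are $\eps_{2n}$-separated.
\item[(c)] Every orbit segment of length $n$ comes within $n^{-1+o(1)}$ of $z_0$.
\end{itemize}
\end{lemma}

\noindent\textsc{Proof of Theorem \ref{genus}.} The derivation of (\ref{suffices}) applies unchanged. Suppose that $|S_n(x)-t|\le L$, and let $\Lambda$ be the largest term of the sum. By Lemma \ref{typical}, $\Lambda\ge n^{p-o(1)}$ and $S_n(x)\le C\Lambda+n^{p+o(1)}$. Hence $n\le n_t=t^{1/p+o(1)}$ and $\Lambda\ge t^{1-o(1)}$. Since $\psi\ge c\varphi^{1+2/p}$, for $n\ge n_0$ we get $S_n''(x)\ge\kappa=t^{1+2/p-o(1)}$.

By (\ref{overlap}) there are at most $Cn_t$ critical words, and each contributes at most $C\kappa^{-1/2}$ to $\cB_L$. The points with $S_n''\delta_n^2\le L$ lie within $C\kappa^{-1/2}$ of $\Sigma_{n_t}$, and each is counted for at most $C$ levels. Thus
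\[
 \cB_L(t)\le Cn_t\kappa^{-1/2}=t^{-1/2+o(1)}.
\]

Now let $0\le l<n\le t^{1/p-\eps}$, and let $x$ lie within $\eps_n/2$ to the right of $R^{-l}z_0$. All points $R^jx$ with $j<n$, $j\ne l$, are at distance at least $\eps_n/2$ from $\Sigma$. For $j<l$ this is because $R^{j-l}z_0\in\Sigma_n\setminus\Sigma$. For $j>l$ it is because the $\eps_n$-neighborhood of $z_0$ is moved rigidly and avoids $\Sigma$ up to time $n-1$. By Lemma \ref{typical}, these terms contribute $o(t)$ to $S_n$ and $o(t^{1+1/p})$ to $S_n'$. So the gap in question has weight at least $ct^{-1-1/p}$. Summing over $l$ and $n$,
\[
 \rho(t)\ge c\,t^{1/p-1-2\eps}.
\]
For $p<2$ and $\eps$ small, this gives $\cB_L=o(\rho)$. \qed

\appendix
\section{Appendix: Technical results}

\subsection{Proof of Lemma \ref{weights}}\label{app-w}

Take $x,\delta,H$ as in \emph{(b)}, and let $I_\eps=\{y\in I:\delta_n(y)\ge\eps\delta\}$. By (\ref{H}), $|S_n'(x)|\le CH/\delta$, and $S_n''(y)\ge cH/\delta_n(y)^2$ whenever $\delta_n(y)\le\delta$. So, for small $\eps$, $S_n'$ is positive at the right end of $I_\eps$ and negative at the left end. Hence $x_w\in I_\eps$. Taking $x$ to be the midpoint of $I$ gives \emph{(a)}.

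For \emph{(b)}, move from $x$ in the direction in which $S_n$ increases. Integrating the bound on $S_n''$ twice, we see that at the corresponding end of $I_\eps$
\[
 S_n\ge S_n(x)+cH(\log(1/\eps)-1)\ge t+1,
\]
provided $\eps=\eps(K)$ is small. (Recall that $H\ge1$.) So $S_n$ takes all values in $[t,t+1]$ on $I_\eps$, where $|S_n'|\le C_\eps H/\delta$. \qed

\subsection{Proof of Lemma \ref{typical}}\label{app-g}

Regard $(M,\omega)$ as a translation surface whose singular points are the zeros of $\omega$ and those of $r$. We use two known theorems: almost every direction is minimal and uniquely ergodic \cite{kms}, and the number of saddle connections of length at most $T$ is $O(T^2)$ \cite{ma}. Almost every direction has no saddle connections. Then $R$ has no finite orbits, the measures in (B1) have no atoms, and (B1) follows.

Near a zero of $r$, the computation leading to (\ref{roof}) gives (B2) with $p_z=p$. Near a zero of $\omega$, choose coordinates in which the orbits are the curves $xy=h$. The crossing time is a sum of two integrals of the form $\int_{\sqrt h}^1b(x,h/x)\,dx/x$, with $b$ smooth and positive. The second derivative of each in $h$ is $b(0,0)/(2h^2)+O(h^{-3/2})$, so $p_z=0$.

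\emph{(a)} Fix $\eps>0$. A saddle connection of length $\ell$ has transverse measure less than $\ell^{-1-\eps}$ for a set of $\beta$ of measure $O(\ell^{-2-\eps})$. By Borel-Cantelli, for almost every $\beta$ this happens only finitely often. A small gap $I$ of level $n$ sweeps out a strip with a singular point on each side. The two points are joined by a saddle connection of length at most $Cn$ and transverse measure proportional to $|I|$. Hence $|I|\ge cn^{-1-\eps}$.

\emph{(b)} Suppose that $R^lx=x+u$, with $0<l\le n$ and $|u|<\eps_{2n}$. Then $u\ne0$, and $R^l$ is the translation by $u$ on the gap $I\ni x$ of level $l$. For one endpoint $e$ of $I$ we have $e-u\in I$. So $e$ and $e-u$ both belong to $\Sigma_{2n}$, which is impossible.

\emph{(c)} The argument is in the spirit of Boshernitzan's \cite{bo}; see \cite{kim} for related Diophantine conditions. Let $J$ be the shorter of the two gaps of level $l+1$ adjacent to $z_0$. Up to time $l$, the $|J|$-neighborhood of $z_0$ is moved rigidly. If $|J|>1/l$, the pigeonhole principle shows that some $R^j$, $1\le j\le l$, translates it by $u$, with $0<|u|<|J|$. Then $z_0-u\in\Sigma_{l+1}$, a contradiction. So $|J|\le1/l$.

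The first return map to $J$ exchanges a bounded number of intervals. Let $h_1<\dots<h_d$ be its return times, and put $h_0=0$. For $i<d$, the set of points of $J$ with return time larger than $h_i$ contains a gap of level $l+1+h_i$. By Kac's formula and \emph{(a)},
\[
 h_{i+1}\le1/\eps_{l+1+h_i}\le(l+1+h_i)^{1+o(1)}.
\]
As $d$ is bounded, $h_d\le l^{1+o(1)}$. By ergodicity, every orbit segment longer than $h_d$ meets the closure of $J$. \qed

\end{document}
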